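# Curious hard Lefschetz for log Calabi–Yau symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the curious hard Lefschetz theorem for the intersection cohomology of every affine log Calabi–Yau symplectic variety with a logarithmic symplectic form and maximal boundary. Symplectic singularities are allowed, and no cell decomposition or normal crossing log symplectic compactification is assumed. As a consequence, the Lam–Speyer theorems for Louise cluster varieties hold for all full-rank cluster varieties with rational singularities, including all locally acyclic ones. We also show that the local intersection cohomology of any symplectic singularity is pure, Hodge–Tate, and zero in odd degrees.

## 1. Introduction

Hausel and Rodriguez-Villegas [HRV] discovered that, on certain affine symplectic varieties $U$ of dimension $2n$, the symplectic class induces isomorphisms
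$$\mathrm{gr}^W_{2n-2k}H^i(U)\simeq \mathrm{gr}^W_{2n+2k}H^{i+2k}(U).$$
This is the *curious hard Lefschetz property*. The main examples, character varieties and cluster varieties, are known or expected to be log Calabi–Yau [GHK, AB, Su1]. We settle the problem of whether this geometry alone forces the property.

### Previous results

* **Character varieties.** Mellit [Me] proved the property for generic $\mathrm{GL}_r$-character varieties, using cell decompositions. It also follows from $P=W$; see [MS] for $\mathrm{GL}_r$ and the preprint [Su2] for reductive groups. We make no new claim about character varieties.
* **Cluster varieties.** Lam and Speyer [LS] proved it for full-rank cluster varieties with the *Louise property*, and showed that their mixed Hodge structures split over $\mathbb Q$. For general locally acyclic cluster varieties of full rank, they described the highest-weight part. Galashin, Lam, Sherman-Bennett and Speyer [GLSS] extended the method to sink-recurrent quivers; see also [LL]. These proofs use recursive open covers and concern smooth varieties.
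* **General varieties.** Harder [Ha] proved it when $U$ has a smooth simple normal crossing (snc) compactification on which the form is logarithmic, everywhere nondegenerate, and of Hodge type $(2,2)$. The minimal model program does not supply such compactifications.
* **Singular varieties.** Tighe [T1] proved a symplectic hard Lefschetz theorem for the intersection cohomology of compact primitive symplectic varieties with isolated singularities. Related local results are in [T2].

### New results

Varieties are complex and quasi-projective. A *symplectic variety* $(U,\sigma)$ is a normal variety with rational singularities and a closed nondegenerate $2$-form on its smooth locus. Its singularities are canonical, and $\sigma$ extends to every resolution [KS, Cor. 1.8]. Write $\dim U=2n$.

An *snc model* of $U$ is a smooth projective snc pair $(\tilde Y,\tilde D)$ with a projective birational morphism $\tilde U=\tilde Y\setminus\tilde D\to U$. The following notions are independent of the model.

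* The form $\sigma$ is *logarithmic* if $\sigma\in H^0(\tilde Y,\Omega^2(\log\tilde D))$.
* The variety $U$ is *log Calabi–Yau* if $\nu(K_{\tilde Y}+\tilde D)=0$, where $\nu$ is Nakayama's numerical dimension.
* The pair $(U,\sigma)$ has *maximal boundary* if $[\sigma^n]\notin W_{4n-1}H^{2n}(\tilde U)$. For logarithmic $\sigma$, this says that $\sigma^n$ has a nonzero residue at some zero-dimensional stratum of $\tilde D$.

A logarithmic $\sigma$ has a class in $H^2(U,\mathbb C)$ (Lemma 2.4). Let $L$ denote cup product with this class on $IH^*(U)=IH^*(U,\mathbb C)$.

**Theorem A.** *Let $(U,\sigma)$ be a symplectic variety of dimension $2n$ that is affine, or more generally projective over an affine variety. Suppose that $\sigma$ is logarithmic and $U$ is log Calabi–Yau.*

1. *For all $i$ and all $k\ge0$,*
$$L^k:\mathrm{gr}_F^{n-k}IH^i(U)\xrightarrow{\ \sim\ }\mathrm{gr}_F^{n+k}IH^{i+2k}(U).$$
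2. *$IH^*(U)$ is Hodge–Tate if and only if the boundary is maximal. In that case*
$$L^k:\mathrm{gr}^W_{2n-2k}IH^i(U)\xrightarrow{\ \sim\ }\mathrm{gr}^W_{2n+2k}IH^{i+2k}(U).$$
3. *If a nonzero multiple of $[\sigma]$ is rational, then each $IH^i(U,\mathbb Q)$ is a direct sum of Tate structures $\mathbb Q(-p)$.*

The log Calabi–Yau hypothesis cannot be dropped. The surface $(\mathbb G_m\setminus\{1\})\times\mathbb G_m$ has the logarithmic symplectic form $d\log x\wedge d\log y$, but $\dim\mathrm{gr}^W_4H^2=2$.

**Theorem B.** *Let $U$ be the spectrum of a finitely generated, skew-symmetrizable upper cluster algebra of full rank, with frozen variables inverted. Put $d=\dim U$, and suppose that $U$ has rational singularities. Then $IH^*(U,\mathbb Q)$ is a direct sum of Tate structures, and for all $p,s$,*
$$\dim\mathrm{gr}^W_{2p}IH^{p+s}(U)=\dim\mathrm{gr}^W_{2d-2p}IH^{d-p+s}(U).$$
*If $d$ is even, every nondegenerate rational Gekhtman–Shapiro–Vainshtein (GSV) form satisfies curious hard Lefschetz on $IH^*(U)$.*

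*In full rank, the hypotheses hold for every locally acyclic cluster algebra, and for every finitely generated upper cluster algebra with a reddening sequence.*

**Theorem C.** *Let $X$ be a symplectic variety of dimension $2n$ and let $x\in X$. The stalk $\mathcal H^{i-2n}(IC_X)_x$ vanishes for odd $i$, and is pure of type $(i/2,i/2)$ for even $i$.*

When $X$ has a symplectic resolution, Theorem C follows from Kaledin's theorem [Ka, Thm. 2.12].

### Method

We use the key idea of [T1]. Wedging with $\sigma^k$ is an isomorphism on the smooth locus, and vanishing and duality carry this isomorphism across the singularities. No hyperkähler metric is needed.

Section 3 makes this an induction that handles all symplectic singularities. Sections 4–6 apply it to the singularities at infinity of a minimal compactification. The additional ingredient there is a local product theorem for dlt log symplectic pairs (Theorem 5.1).

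## 2. Preliminaries

### Hodge modules

Let $Y$ be a Cohen–Macaulay variety of dimension $d$, and put $\mathbf D=R\mathcal Hom(-,\omega_Y)$. For $M\in D^b\mathrm{MHM}(Y)$ set
$$\Omega^p(M)=\mathrm{gr}^F_{-p}\mathrm{DR}(M)[p-d]\in D^b_{\rm coh}(Y),\qquad I\Omega^p_Y=\Omega^p(IC_Y).$$
Functors on Hodge modules are derived. We use the following facts from Saito's theory [Sa1, Sa2]; see also [KS, §4].

* **(H1)** The functor $\mathrm{gr}^F\mathrm{DR}$ commutes with proper direct images, étale pullbacks and external products.
* **(H2)** For a dense open embedding $j:U\to Y$, we have $\mathbf D\,\Omega^p(j_*IC_U)\simeq\Omega^{d-p}(j_!IC_U)$. In particular, $\mathbf D\,I\Omega_Y^p\simeq I\Omega_Y^{d-p}$.
* **(H3)** $I\Omega^p_Y=0$ unless $0\le p\le d$, and $\mathcal H^q(I\Omega_Y^p)=0$ for $p+q>d$.
* **(H4)** If $Y$ is projective, then $H^q(Y,\Omega^p(j_*IC_U))=\mathrm{gr}_F^pIH^{p+q}(U)$.
* **(H5)** If $(Y,D)$ is snc and $U=Y\setminus D$, then $\Omega^p(j_*IC_U)=\Omega^p_Y(\log D)$ and $\Omega^p(j_!IC_U)=\Omega^p_Y(\log D)(-D)$.

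### Thin complexes

Call $K\in D^b_{\rm coh}(Y)$ *thin* if
$$\operatorname{codim}\operatorname{Supp}\mathcal H^q(K)\ge 2q+2\qquad\text{for all }q>0.$$
This condition is étale local. It passes to direct summands, to direct images under finite surjections, and to external products with vector bundles on smooth varieties.

The next lemma is a form of the uniqueness of coherent intermediate extensions; compare [ArB].

**Lemma 2.1.** *Let $\varphi:K\to K'$ be an isomorphism outside a closed set of codimension at least two. If $K,K',\mathbf DK,\mathbf DK'$ are thin, then $\varphi$ is an isomorphism.*

*Proof.* Suppose that the cone $C$ is nonzero. Localize at a generic point of its support, of codimension $c\ge2$. There the four thin complexes lie in degrees $\le c/2-1$. Hence $C$ lies in degrees $\le c/2-1$, and $\mathbf DC$ lies in degrees $\le c/2$.

The cohomology of $C$ has finite length, so $\mathcal H^i(\mathbf DC)$ is the Matlis dual of $\mathcal H^{c-i}(C)$. Thus $C$ also lies in degrees $\ge c/2$, a contradiction. ∎

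### Three standard lemmas

**Lemma 2.2.** *Let $f_1,\dots,f_m$ be functions vanishing at $x\in X$, and let $Z=V(f_1,\dots,f_m)$. Suppose that $\hat{\mathcal O}_{X,x}$ is the power series ring $R_0[[f_1,\dots,f_m]]$ over a $\mathbb C$-subalgebra $R_0$. Then an étale neighbourhood of $x$ has an étale map to $Z\times\mathbb A^m$ that sends $x$ to $(x,0)$ and has last coordinates $f_1,\dots,f_m$.*

*Proof.* The isomorphism $\hat{\mathcal O}_{Z,x}\simeq R_0$ gives a formal retraction onto $Z$. By Artin approximation [Ar], it agrees modulo $\mathfrak m_x^2$ with a morphism $r$ from an étale neighbourhood to $Z$. The map of completed local rings induced by $(r,f)$ agrees modulo $\mathfrak m_x^2$ with an isomorphism, so it is an isomorphism. ∎

**Lemma 2.3.** *A symplectic variety $U$ with logarithmic form is log Calabi–Yau in either of these cases:*

* *(a) $U=P\setminus B$, where $P$ is normal and projective, $B$ is a reduced divisor, and $K_P+B\sim_{\mathbb Q}0$;*
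* *(b) $U$ contains an algebraic torus as an open subset.*

*Proof.* In case (b), let $(P,B)$ be a smooth projective toric compactification of the torus. In both cases choose an snc model dominating $P$. The pushforward of $\tilde D$ is at most $B$. Hence $K_{\tilde Y}+\tilde D$ is $\mathbb Q$-linearly equivalent to a divisor whose positive part is exceptional over $P$, and $\nu\le0$. The section $\sigma^n$ gives $\nu\ge0$. ∎

**Lemma 2.4.** *Let $U$ have rational singularities and let $\rho:\tilde U\to U$ be a projective resolution. Then $H^2(U)\to H^2(\tilde U)$ is injective, and its image contains $F^2H^2(\tilde U)$.*

*Proof.* We have $R^1\rho_*\mathcal O=R^2\rho_*\mathcal O=0$. The exponential sequence shows that $R^1\rho_*\mathbb Z=0$ and that $H^2$ of each fibre is spanned by Chern classes of line bundles. Therefore $F^2H^2$ of each fibre vanishes. Now use the Leray sequence
$$0\to H^2(U)\to H^2(\tilde U)\to H^0(U,R^2\rho_*\mathbb C).\qquad ∎$$

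### The Lefschetz morphisms

Let $Y$ be normal and Cohen–Macaulay, let $D$ be a reduced divisor (possibly empty), and let $j:U=Y\setminus D\to Y$ be the inclusion. The snc locus $Y^\circ$ of $(Y,D)$ has complement of codimension at least two. Choose a projective resolution $\rho:\tilde Y\to Y$ that is an isomorphism over $Y^\circ$, with $\tilde D=\rho^{-1}(D)_{\rm red}$ an snc divisor.

Suppose that $(U,\sigma)$ is symplectic, that $\sigma\in H^0(\Omega^2_{\tilde Y}(\log\tilde D))$, and that $\sigma$ is nondegenerate as a logarithmic form on $Y^\circ$. The decomposition theorem gives morphisms in $D^b\mathrm{MHM}(U)$
$$IC_U\xrightarrow{a}\rho_*\mathbb Q_{\tilde U}[2n]\xrightarrow{b}IC_U,\qquad ba=\mathrm{id}.$$
Using (H1) and (H5), define
$$\varphi_k:\Omega^{n-k}(j_*IC_U)\xrightarrow{a}R\rho_*\Omega^{n-k}_{\tilde Y}(\log\tilde D)\xrightarrow{\sigma^k\wedge}R\rho_*\Omega^{n+k}_{\tilde Y}(\log\tilde D)\xrightarrow{b}\Omega^{n+k}(j_*IC_U).\tag{2.1}$$
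On $Y^\circ$ this is wedging with $\sigma^k$, which is an isomorphism by linear algebra.

## 3. Symplectic singularities

**Theorem 3.1.** *Let $X$ be a symplectic variety of dimension $2n$. Every $I\Omega_X^p$ is thin, and every $\varphi_k:I\Omega_X^{n-k}\to I\Omega_X^{n+k}$ is an isomorphism.*

*Proof.* On any open subset, the first assertion implies the second, by (H2) and Lemma 2.1. We prove thinness by induction on $n$. The case $n=0$ is trivial. Write $K^p=I\Omega^p_X$.

*Step 1: reduction to a point.* The Poisson bracket extends to $\mathcal O_X$ by normality. Suppose that it does not vanish at $x$, and choose $u,v\in\mathfrak m_x$ with $\{u,v\}(x)\neq0$. The derivations $\{u,-\}$ and $\{v,-\}$ have an invertible matrix of values on $u,v$. By the Nagata–Zariski–Lipman theorem [Ma, Thm. 30.1], $\hat{\mathcal O}_{X,x}=R_0[[u,v]]$ for a subalgebra $R_0$.

By Lemma 2.2, $X$ is étale locally $S\times\mathbb A^2$, where $S=V(u,v)$. Thus $S$ has rational singularities near $x$. At smooth points of $S$ near $x$, the variety $X$ is smooth and $\sigma|_S$ is nondegenerate, because $\{u,v\}\ne0$. So $S$ is symplectic near $x$. By induction and (H1), the $K^p$ are thin near $x$.

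The variety $X$ has finitely many symplectic leaves [Ka, Thm. 2.3], so the bracket vanishes at only finitely many points. We may therefore assume that $X$ is affine and that the theorem holds on $X^*=X\setminus\{x\}$. Since $x$ has codimension $2n$, it remains to show that
$$\mathcal H^q(K^p)_x=0\qquad\text{for } q\ge n.\tag{3.1}$$

*Step 2: $\mathcal H^q(K^p)=0$ for $p<q<2n-p$.* By local duality and (H2), the local cohomology $H^q_x(K^p)$ is the Matlis dual of $\mathcal H^{2n-q}(K^{2n-p})_x$. This vanishes by (H3), since $p+q<2n$. Hence the composite
$$H^q(X,K^p)\longrightarrow H^q(X^*,K^p)\xrightarrow[\sim]{\ \varphi_{n-p}\ }H^q(X^*,K^{2n-p})$$
is injective. The morphism $\varphi_{n-p}$ is defined on all of $X$, so this composite factors through $H^q(X,K^{2n-p})$. That group vanishes by (H3), since $X$ is affine and $q>p$. Thus $H^q(X,K^p)=0$, which proves the claim.

*Step 3: $\mathcal H^{2n-p}(K^p)_x=0$ for $p\le n$.* The stalk of the filtered analytic de Rham complex gives a spectral sequence
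$$E_1^{p,q}=\mathcal H^q(K^p)^{\rm an}_x\Longrightarrow\mathcal H^{p+q-2n}(IC_X)_x.\tag{3.2}$$
Differentials out of position $(p,2n-p)$ vanish by (H3). Differentials into it start at positions $(p',2n-1-p')$ with $p'\le n-1$, and these terms vanish by Step 2. So $E_1^{p,2n-p}$ is a subquotient of $\mathcal H^0(IC_X)_x$, which is zero by the support condition for $IC_X$.

Finally, let $q\ge n$. If $p+q>2n$, apply (H3). If $p+q=2n$, apply Step 3. If $p+q<2n$, then $p<q$ and Step 2 applies. This proves (3.1). ∎

**Proof of Theorem C.** The isomorphisms $K^p\simeq K^{2n-p}$ and (H3) give $\mathcal H^q(K^p)=0$ for $q>p$. So the filtration that (3.2) induces on $H=\mathcal H^{i-2n}(IC_X)_x$ satisfies $F^{\lceil i/2\rceil}H=H$.

Let $\iota$ be the inclusion of $x$. The adjunction $IC_X\to\iota_*\iota^*IC_X$ induces a filtered morphism of de Rham complexes. Therefore the Hodge filtration of the mixed Hodge structure $H$ also satisfies $F^{\lceil i/2\rceil}H=H$.

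By Hodge symmetry, every Hodge type $(p,q)$ of $H$ has $p,q\ge i/2$. Since $IC_X$ is pure and $\iota^*$ does not increase weights, $p+q\le i$. Hence $p=q=i/2$. This last argument follows [Ka]. ∎

## 4. A minimal compactification

**Proposition 4.1.** *Let $(U,\sigma)$ be as in Theorem A. There is a projective $\mathbb Q$-factorial dlt pair $(Y,D)$, with $D$ reduced, such that:*

1. *$U'=Y\setminus D$ has a projective crepant birational morphism to $U$, and $(U',\sigma)$ is symplectic;*
2. *$\sigma$ is a nondegenerate logarithmic form on the snc locus $Y^\circ$.*

*Proof.* Choose a normal projective compactification $\bar U$ whose boundary is the support of an effective Cartier divisor $A$. Choose an snc model $(\tilde Y,\tilde D)$ mapping to $\bar U$, and write $A$ also for its pullbacks.

For small rational $\varepsilon>0$, the pair $(\tilde Y,\tilde D-\varepsilon A)$ is klt. Its minimal model program over $\bar U$ with ample scaling terminates [BCHM]. Since $A$ is trivial over $\bar U$, this is also a $(K_{\tilde Y}+\tilde D)$-program. Its output $(Y_1,D_1)$ is therefore $\mathbb Q$-factorial and dlt, and $U'=Y_1\setminus D_1$ is the preimage of $U$.

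The divisor $K_{U'}$ is nef over $U$, and $U$ is canonical. By the negativity lemma, $U'\to U$ is crepant. This gives (1). Since $\sigma$ is logarithmic,
$$E_1=\operatorname{div}(\sigma^n)+D_1\sim K_{Y_1}+D_1$$
is effective and supported on $D_1$.

We have $\nu(K_{Y_1}+D_1)=0$. For a projective $\mathbb Q$-factorial dlt pair of numerical dimension zero, the minimal model program with ample scaling terminates [Go]. Denote its steps by $(Y_i,D_i)$, and the transforms of $E_1$ by $E_i$.

We claim that $Y_i\setminus D_i=U'$ for all $i$. Assume this for $i$. Contracted curves are $E_i$-negative, so they lie in $D_i$. Thus $U'$ embeds in $U''=Y_{i+1}\setminus D_{i+1}$ as an open subset whose complement has codimension at least two. By hypothesis there is a proper morphism $U'\to Q$ with $Q$ affine. It extends to $U''$ by normality. Properness makes $U'$ closed in $U''$, so $U'=U''$.

On the final model $(Y,D)$, the effective divisor $E=\operatorname{div}(\sigma^n)+D$ is nef of numerical dimension zero, so $E=0$. Every divisor of $Y$ appears on $\tilde Y$, so $\sigma$ is a section of $\Omega^2(\log D)$ on $Y^\circ$. It is nondegenerate because $E=0$. ∎

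## 5. The local structure at infinity

**Theorem 5.1.** *Let $(Y,D)$ be a $\mathbb Q$-factorial dlt pair with $D$ reduced. Suppose that its snc locus carries a closed nondegenerate logarithmic $2$-form $\sigma$. Then, Zariski locally on $Y$, there is a finite surjection $g:Y'\to Y$ from a normal variety, étale in codimension one, with the following property. At each point $z\in D'=g^*D$, the pair $(Y',D')$ is étale locally isomorphic to*
$$W\times(\mathbb A^m,\{t_1\cdots t_m=0\})\quad\text{at }(z,0),$$
*where $W$ is the smallest stratum of $D'$ through $z$.*

*Proof. Step 1: the cover.* Shrink $Y$ so that each component $D_i$ satisfies $r_iD_i=\operatorname{div}(u_i)$ for some $r_i>0$. Let $Y'$ be the normalization of $Y$ in the field generated by roots $f_i=u_i^{1/r_i}$. Then $g$ is étale in codimension one, hence étale over the smooth locus of $Y$, and $\operatorname{div}(f_i)=g^*D_i$.

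The pair $(Y',D')$ is dlt by [KM, Prop. 5.20]. The pullback of $\sigma$ is logarithmic and nondegenerate in codimension one, hence on the whole snc locus of $(Y',D')$.

Work near $z$. Let $f_1,\dots,f_m$ be those $f_i$ that vanish at $z$, and put $I=(f_1,\dots,f_m)$ and $W=V(I)$. We use two facts about dlt pairs [KM, Thm. 5.22], [Ko, Thms. 4.16 and 4.19]:

* the underlying variety has rational singularities, so it is Cohen–Macaulay;
* the strata have the expected codimension, meet the snc locus, are normal, and underlie dlt pairs.

Thus $f_1,\dots,f_m$ is a regular sequence. The scheme $W$ is Cohen–Macaulay and generically reduced, hence reduced, and it has rational singularities. At a smooth point of $W$, the variety $Y'$ is smooth and the $f_i$ are part of a coordinate system. So $W_{\rm reg}$ lies in the snc locus.

*Step 2: an Euler vector field.* Along $W_{\rm reg}$ we have
$$\Omega^1_{Y'}(\log D')|_W=\Omega^1_W\oplus\bigoplus_i\mathcal O_W\,d\log f_i.$$
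Accordingly, write
$$\sigma|_W=\sum_{i<l}c_{il}\,d\log f_i\wedge d\log f_l+\sum_i d\log f_i\wedge\beta_i+\theta,$$
where $c_{il},\beta_i,\theta$ are forms on $W_{\rm reg}$ of degrees $0,1,2$. The differential $d$ preserves $I\cdot\Omega^\bullet(\log D')$. Hence $d\sigma=0$ implies that the $c_{il}$ are constant and the $\beta_i$ are closed.

Let $e$ be the section of $T_{Y'}(-\log D')|_{W_{\rm reg}}$ that annihilates $\Omega^1_W$ and pairs to $1$ with each $d\log f_i$. In coordinates, $e=\sum f_i\,\partial/\partial f_i$. Then
$$\iota_e(\sigma|_W)=\sum_i a_i\,d\log f_i+\beta,$$
with constants $a_i$ and the closed form $\beta=\sum\beta_i$.

Since $W$ has rational singularities, $\beta$ extends to a resolution $\pi:\tilde W\to W$ [KS, Cor. 1.8], and $R^1\pi_*\mathbb C=0$. Thus $\beta=dh$ for a holomorphic function $h$ on $W$ near $z$. Extend $h$ holomorphically to $Y'$ near $z$. On the snc locus, define a logarithmic vector field $\xi$ by
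$$\iota_\xi\sigma=\sum_i a_i\,d\log f_i+dh.$$
By nondegeneracy, $\xi|_{W_{\rm reg}}=e$.

By normality, $\xi$ is a derivation of $\mathcal O^{\rm an}_{Y',z}$, and each $\xi(f_i)/f_i$ is holomorphic. Since $W$ is reduced, the equality $\xi|_{W_{\rm reg}}=e$ gives
$$\xi(\mathcal O^{\rm an}_{Y',z})\subset I,\qquad \xi(f_i)/f_i\equiv1\pmod I.\tag{5.1}$$

*Step 3: the product.* Let $R=\hat{\mathcal O}_{Y',z}$. By (5.1), $\xi$ acts on $I^kR/I^{k+1}R$ as multiplication by $k$. Since $R$ is $I$-adically complete, $\xi:IR\to IR$ is bijective. As $\xi(R)\subset IR$, we obtain $R=R_0\oplus IR$, where $R_0=\ker\xi$ is a subalgebra.

The $f_i$ form a regular sequence, so $\mathrm{gr}_IR=R_0[f_1,\dots,f_m]$. Hence $R=R_0[[f_1,\dots,f_m]]$, and Lemma 2.2 finishes the proof. ∎

**Corollary 5.2.** *In Theorem 5.1, let $j:U'=Y\setminus D\to Y$ be the inclusion. All the complexes $\Omega^p(j_*IC_{U'})$ and $\Omega^p(j_!IC_{U'})$ are thin.*

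*Proof.* The statement is local on $Y$. Put $V=Y'\setminus D'$. It is a symplectic variety, and $IC_{U'}$ is a direct summand of $g_*IC_V$. Since $g_*$ commutes with $j_*$ and $j_!$, it suffices to prove the statement on $Y'$. On $V$ it is Theorem 3.1.

Let $z\in D'$ and take the chart of Theorem 5.1. Its image is an open neighbourhood of $(z,0)$ in $W\times\mathbb A^m$, so it contains a point $(z,t)$ with $t\in\mathbb G_m^m$. At this point $W\times\mathbb A^m$ is étale locally isomorphic to $V$. By Theorem 3.1 and (H1), every $I\Omega^a_W$ is thin near $z$.

Let $B=\{t_1\cdots t_m=0\}$. By (H1) and (H5), the two complexes in the chart are
$$\bigoplus_a I\Omega_W^a\boxtimes\Omega^{p-a}_{\mathbb A^m}(\log B)\qquad\text{and}\qquad\bigoplus_a I\Omega_W^a\boxtimes\Omega^{p-a}_{\mathbb A^m}(\log B)(-B).$$
Both are thin near $(z,0)$. ∎

**Remark.** Suppose that $U$ in Theorem A is smooth. Then $U'=U$, and $V$ is smooth by purity of the branch locus. The argument above shows that each $W$ is smooth at $z$. So $U$ has a projective log symplectic compactification that is snc in the orbifold sense.

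## 6. Proof of Theorem A

**Part (1).** Take $(Y,D)$ and $U'$ from Proposition 4.1. Every snc model of $U'$ is an snc model of $U$, so the morphisms (2.1) are defined on $Y$. They are isomorphisms on $Y^\circ$. By Corollary 5.2 and (H2), their sources and targets are thin, as are the duals of these. By Lemma 2.1, they are isomorphisms on $Y$.

By (H4), they induce isomorphisms
$$\mathrm{gr}_F^{n-k}IH^i(U')\xrightarrow{\sim}\mathrm{gr}_F^{n+k}IH^{i+2k}(U').$$
These are the graded maps of $b\circ([\sigma]^k\cup-)\circ a$. Cup product with a class of $H^*(U')$ commutes with every morphism in the derived category of sheaves on $U'$. By Lemma 2.4, $[\sigma]$ is such a class. So this composite equals $L^k$.

Finally, $IC_U$ is a direct summand of the direct image of $IC_{U'}$ in $D^b\mathrm{MHM}(U)$. Thus $IH^*(U)$ is a direct summand of $IH^*(U')$, compatibly with mixed Hodge structures and with the action of $H^*(U)$. This proves (1).

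The remaining deductions adapt arguments of [Ha] and [LS].

**Part (2).** Suppose that $IH^*(U)$ is Hodge–Tate. Then the nonzero class $L^n1\in F^{2n}IH^{2n}(U)$ does not lie in $W_{4n-1}$. So the boundary is maximal.

Conversely, suppose that the boundary is maximal. We use Deligne's bigrading $I^{p,q}$, which is functorial and multiplicative. Let $\tau$ be the $I^{2,2}$-component of $\sigma$ in
$$H^0(\tilde Y,\Omega^2(\log\tilde D))=F^2H^2(\tilde U)=I^{2,0}\oplus I^{2,1}\oplus I^{2,2}.$$
Then $[\tau^n]\equiv[\sigma^n]$ modulo $W_{4n-1}$, so $\tau^n\neq0$. Since $\nu=0$, we have $h^0(K_{\tilde Y}+\tilde D)=1$. Hence $\tau^n$ is a nonzero constant multiple of $\sigma^n$. So $\tau$ is also a logarithmic symplectic form on $U$, and (1) applies to it.

Cup product with $\tau$ has bidegree $(2,2)$. Put $h^{p,q}=\sum_i\dim I^{p,q}IH^i(U)$. By (1) for $\tau$ and by Hodge symmetry,
$$h^{p,q}=h^{2n-p,\;q+2n-2p},\qquad h^{p,q}=h^{q,p}.$$
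Fix $\delta$ and set $\eta(p)=h^{p,p-\delta}$. The first identity gives $\eta(p)=\eta(2n-p)$. Conjugating it by the second gives $\eta(p)=\eta(2n-p+2\delta)$. Thus $\eta$ has period $2\delta$ and finite support, so it vanishes unless $\delta=0$. Therefore $IH^*(U)$ is Hodge–Tate.

Now $F^p\cap W_{2p}$ maps isomorphically onto both $\mathrm{gr}_F^p$ and $\mathrm{gr}^W_{2p}$. The operator $L$ sends it into $F^{p+2}\cap W_{2p+4}$. So the statement for $W$ follows from (1).

**Part (3).** On the total space $IH^*(U)$, put $M_l=F^{n-l}$. We have $LM_l\subset M_{l-2}$, and $L^k:\mathrm{gr}^M_k\to\mathrm{gr}^M_{-k}$ is an isomorphism by (1). Hence $M$ is the monodromy filtration of the nilpotent operator $L$. This filtration is unchanged by rescaling $L$, so $F$ is defined over $\mathbb Q$.

In particular $F=\bar F$, so only Hodge types $(p,p)$ occur. The rational subspaces $F^p\cap W_{2p}$ give the required splitting. ∎

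When $U$ is projective, (1) is the symplectic hard Lefschetz theorem of [T1], with no restriction on the singular locus.

## 7. Proof of Theorem B

Let $(b_{ik})$ be the $d\times r$ extended exchange matrix of a seed $x_1,\dots,x_d$. It has rank $r$. Put $y_k=\prod_i x_i^{b_{ik}}$. The exchange relations are
$$x_kx_k'=N_k(1+y_k),\qquad 1\le k\le r,$$
where $N_k$ and $y_k$ are Laurent monomials not involving $x_k$.

The variety $U$ is normal. It contains the initial torus $T$ and the adjacent tori $T_1,\dots,T_r$ as open subsets. Let $V$ be their union. Full rank implies $\mathcal O(U)=\mathcal O(V)$ [BFZ, Cor. 1.9]. Since $U$ is normal and affine, $U\setminus V$ has codimension at least two.

**The symplectic form.** Suppose first that $d$ is even. A rational GSV form is
$$\sigma=\sum_{i<l}\lambda_{il}\,d\log x_i\wedge d\log x_l,$$
where $\lambda$ is a rational skew-symmetric matrix with $\lambda_{ik}=c_kb_{ik}$ for $k\le r$, for some positive rationals $c_k$.

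Such matrices exist by skew-symmetrizability, and one can be chosen nondegenerate. Indeed, by full rank the radical of $\lambda$ meets $\mathbb Q^r$ trivially. Choose a complement to the radical that contains $\mathbb Q^r$. The radical has even dimension, so we may add a form that is nondegenerate on it and has this complement as its kernel.

Fix a nondegenerate $\lambda$. The terms of $\sigma$ involving $x_k$ add up to
$$c_k\,d\log y_k\wedge d\log x_k=c_k\,d\log y_k\wedge d\log(N_k/x_k').$$
So the expression for $\sigma$ on $T_k$ comes from the invertible monomial substitution $x_k\mapsto N_k/x'_k$. Hence $\sigma$ is symplectic on $V$, and therefore on $U_{\rm reg}$.

A wedge product of forms $d\log f$ has at most logarithmic poles along any divisor. So $\sigma$ is logarithmic, and $U$ is log Calabi–Yau by Lemma 2.3(b).

**Rationality of its class.** Rescale $\sigma$ so that $\lambda$ is integral and the $c_k$ are even integers. For invertible holomorphic functions $f,g$, Deligne [De] constructs a line bundle with holomorphic connection of curvature $(2\pi i)^{-1}d\log f\wedge d\log g$. Its holonomy around small loops about a divisor tends to the tame symbol, up to inversion. Taking tensor products gives such a bundle on $T$ with curvature $\sigma/2\pi i$.

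The complement $V\setminus T$ is the disjoint union of the smooth divisors $\{y_k=-1\}\subset T_k$. Along the $k$-th divisor, $x_k$ vanishes to order one and the other $x_i$ are units. The tame symbol there is $y_k^{\pm c_k}=1$. As the curvature is holomorphic on $V$, the bundle and its connection extend to $V$. Therefore $(2\pi i)^{-2}[\sigma]$ is rational in $H^2(V)$.

The map $H^2(U)\to IH^2(U)$ is injective by Lemma 2.4, because pullback to a resolution factors through it. The map $IH^2(U)\to H^2(V)$ is injective by the cosupport condition for $IC_U$, because $U\setminus V$ has codimension at least two. Both maps are defined over $\mathbb Q$. Hence $(2\pi i)^{-2}[\sigma]\in H^2(U,\mathbb Q)$.

Parts (3) and (2) of Theorem A now give all the assertions for even $d$.

**Odd dimension.** Add an isolated frozen variable, which replaces $U$ by $U\times\mathbb G_m$. The splitting for $U$ follows from the Künneth formula. For fixed $s$, let
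$$P_s(t)=\sum_p\dim\mathrm{gr}^W_{2p}IH^{p+s}(U)\,t^p.$$
By the even case, the coefficients of $(1+t)P_s(t)$ are symmetric about $(d+1)/2$. Hence those of $P_s(t)$ are symmetric about $d/2$.

**The two classes of examples.** A locally acyclic cluster algebra is finitely generated and equals its upper cluster algebra. In full rank its spectrum is smooth [Mu]. So the theorem applies, with $IH^*=H^*$.

Now suppose that $\mathcal O(U)$ is finitely generated and that the seed has a reddening sequence. The form $\Omega=\bigwedge_i d\log x_i$ generates $\omega_U$, since it does so on $V$. Along a divisorial valuation $v$, this form has a pole only if $v$ is a toric valuation of $T$.

Suppose that such a $v$ has a centre on $U$. Then $v$ is nonnegative on every Laurent monomial occurring in an element of $\mathcal O(U)$. Thus $v(x_i)\ge0$ for all $i$, with equality for frozen $i$.

The reddening sequence provides, for each $k\le r$, a cluster variable with $g$-vector $-e_k$. Since $F$-polynomials have constant term $1$ [GHKK], its Laurent expansion contains $x_k^{-1}$ times a monomial in the frozen variables. Hence $v(x_k)\le0$, and $v$ is trivial, a contradiction.

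So $\Omega$ has no pole on any resolution of $U$. The singularities of $U$ are therefore canonical, and hence rational. ∎
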